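\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{a4}
\usepackage{amssymb}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Rea}{Re}

\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}

\title{Functions in the Selberg class which satisfy the Riemann hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract} From the recently obtained zero-free half-plane $\Rea s>7/8$ for the Riemann zeta function we construct functions in the Selberg class, of any degree $d>16$, whose non-trivial zeros are all simple and lie on the critical line. The construction also shows that factorization into primitive functions is not unique in the Selberg class.
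\end{abstract}

\section{Introduction} The Selberg class $\cS$, introduced in \cite{Se}, consists of the Dirichlet series
\begin{equation}\label{eq:DS}
F(s)=\sum_{n=1}^\infty \frac{a(n)}{n^s},\quad s=\sigma+it,\quad \sigma>1,
\end{equation}
with the following four properties, where we write $f^*(s)=\overline{f(1-\overline{s})}$.
\begin{enumerate}
\item[(S1)] $a(n)=\cO(n^\eps)$ for every $\eps>0$.
\item[(S2)] $\log F(s)=\sum b(n)n^{-s}$, where $b(n)$ vanishes unless $n$ is a prime power, and $b(n)=\cO(n^\theta)$ for some $\theta<1/2$.
\item[(S3)] $(s-1)^kF(s)$ is entire of finite order for some integer $k\ge 0$.
\item[(S4)] $\gamma F=\omega(\gamma F)^*$ with a root number $\omega$ of modulus $1$ and a Gamma factor
\begin{equation}\label{eq:gamma}
\gamma(s)=Q^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j),\quad Q>0,\quad\lambda_j>0,\quad \Rea\mu_j\ge 0.
\end{equation}
\end{enumerate}
The number $d=2\sum\lambda_j$ is the degree of $F$. The functional equation can also be written
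\begin{equation}\label{eq:FE}
F=\chi F^*,\quad \chi:=\omega\gamma^*/\gamma.
\end{equation}

We say that $F$ satisfies the Riemann hypothesis if it has no zeros for $\sigma>1/2$, and we denote the multiplicative semigroup of these $F\in\cS$ by $\cR$. Selberg conjectured that $\cR=\cS$. To our knowledge it has remained open whether $\cR$ contains a single function apart from the constant $1$.

Examples are known when some of the axioms are given up. A sum $E+\chi E^*$ can only vanish on the critical line if one of the two terms dominates on each side of the line. This Hermite--Biehler argument was applied to shifts of the zeta function by Taylor \cite{Ta}, by Lagarias and Suzuki \cite{L:S} and by Lagarias \cite{La}, who also showed that the zeros become evenly spaced. Closest to our construction are the approximations to $\zeta$ studied by Gonek \cite{Go}, where $E$ is a finite Euler product. None of these sums is a Dirichlet series with an Euler product. In the other direction, Seip \cite{Sp} and Bochkov and Romanov \cite{B:R} constructed Euler products with prescribed zeros by approximating Mellin integrals by sums over primes, but without a functional equation.

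A second open question concerns factorization. A function $F\ne 1$ in $\cS$ is primitive if it is not the product of two elements different from $1$. Conrey and Ghosh \cite{C:G} proved that every $F\neq 1$ has degree at least $1$, and is therefore a product of primitive functions. It is conjectured that this factorization is unique, and that $\zeta$ divides every $F\in\cS$ with a pole at $s=1$. The second statement extends Dedekind's conjecture for number fields. Both would follow from Selberg's orthonormality conjecture, see \cite{C:G}, \cite{Mu} and the survey \cite{Pe}.

We shall show that $\cR$ is uncountable and that both factorization conjectures are false. The only deep input is the quasi-Riemann hypothesis, obtained in \cite{O1} in the following form.

\begin{thm}[OpenAI]\label{thm:quasi} No Dirichlet $L$-function, the Riemann zeta function included, has a zero in the half-plane $\sigma>7/8$.
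\end{thm}

A second proof, with $11/12$ in place of $7/8$, is given in \cite{O2}. Both papers are recent preprints, and we use the result without reproving it. To make the dependence clear, we prove our theorems for an arbitrary zero-free half-plane $\sigma>1-\delta$. Theorem~\ref{thm:quasi} is needed only to know that some $\delta>0$ is admissible.

Part of the method resembles the treatment by Berg and L\'opez \cite{B:L} of the Urbanik densities
$$
e_c(x)=\frac{1}{2\pi}\int_{-\infty}^\infty x^{iy-1}\Gamma(1-iy)^c\,dy,\quad x>0.
$$
There a function is defined by Mellin inversion of a power of $\Gamma$. Its properties are found by moving the line of integration under the control of a uniform Stirling estimate, and for small $x$ the main term comes from the singularity which is met on the way. Here we work with
\begin{equation}\label{eq:g}
g(x)=\frac{1}{2\pi i}\int_{b-i\infty}^{b+i\infty} x^{w-1}\Log(1+\Theta(w))\,dw,\quad \Theta=\chi e^{M^*-M},
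\end{equation}
where $\Log$ is the principal logarithm, $b>1/2$, and $M$ is an unknown function, holomorphic in a strip around the critical line. For $M=0$ this is a logarithmic series in the analogues of $e_1,e_2,\ldots$, with the Gamma quotient $\chi$ in the role of $\Gamma$.

We use $g(p)\log p$ as the coefficient of $F$ at the prime $p$. Moving the line across the pole of $\zeta'/\zeta$ then gives $\log F=\Log(1+\Theta)+TM$, and the zero-free half-plane makes the remainder $TM$ holomorphic on both sides of the critical line. If $TM=M$, then $F=e^M+\chi e^{M^*}$ is an Euler product and a Hermite--Biehler sum at the same time.

\section{Main results}
In the three theorems below $\delta$ is a fixed number with $0<\delta\le 1/2$.

\begin{thm}\label{thm:main} Assume that $\zeta(s)\neq 0$ for $\sigma>1-\delta$. Let $\lambda_j,\mu_j$ as in \eqref{eq:gamma} be given with $d>2/\delta$, and let $m\ge 5$ be an integer. For all sufficiently large $Q$ and all $\omega$ of modulus $1$ there is an entire function $F\in\cS$ with Gamma factor $\gamma$ and root number $\omega$ such that the following holds.
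\begin{enumerate}
\item[(i)] Apart from the trivial zeros at the poles of $\gamma$, all zeros of $F$ are simple and lie on the line $\sigma=1/2$.
\item[(ii)] For some $\alpha<1$ the positive ordinates $t_1<t_2<\cdots$ of these zeros satisfy
\begin{equation}\label{eq:gaps}
t_{n+1}-t_n=\frac{2\pi}{d\log t_n}\left[1+\cO\left((\log t_n)^{\alpha-1}\right)\right],\quad n\to\infty.
\end{equation}
\item[(iii)] We have $|a(p)|\le p^{-1/4}$ for all primes $p$, and
\begin{equation}\label{eq:Euler}
F(s)=\prod_{p>2}\prod_{j=1}^m\left(1-\frac{\beta_{j,p}}{p^s}\right)^{-1},\quad \sigma>1,
\end{equation}
where $|\beta_{j,p}|=1$ and $\beta_{1,p}\cdots\beta_{m,p}=1$.
\end{enumerate}
\end{thm}

By Theorem~\ref{thm:quasi} we may take $\delta=1/8$, and this gives:

\begin{cor}\label{thm:RH} For every real $d>16$ the Selberg class contains a function of degree $d$ which satisfies the Riemann hypothesis and has only simple non-trivial zeros. It also contains a primitive function which satisfies the Riemann hypothesis.
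\end{cor}

\begin{rem}\label{thm:remark1} {\rm Let $d=m\ge 17$ and $\gamma(s)=N^{s/2}\pi^{-ds/2}\Gamma(s/2)^d$, where $N$ is a large power of $2$. Then $F$ has the Euler factors and the functional equation of a tempered $L$-function of degree $d$ and conductor $N$, as axiomatized in \cite{FPRS}. However, $\sum|a(p)|^2/p$ converges by (iii), while Selberg's orthonormality conjecture requires divergence. Adding the Riemann hypothesis to the axioms therefore forces neither orthonormality nor, by Corollary~\ref{thm:RH}, an integral degree. Our results give no new information about the zeros of $\zeta$ or of automorphic $L$-functions.}
\end{rem}

If the bound on the degree is doubled, all twists by Dirichlet characters can be treated at once.

\begin{thm}\label{thm:twist} Assume that no Dirichlet $L$-function vanishes for $\sigma>1-\delta$. Let $\lambda_j,\mu_j$ be given with $d>4/\delta$, let $m\ge5$, and choose a number $\omega_\psi$ of modulus $1$ for each primitive character $\psi$. For all sufficiently large $Q$ there is a series \eqref{eq:DS} with the property {\rm (iii)} such that for every primitive $\psi$, of conductor $q\ge1$,
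$$
F_\psi(s)=\sum_{n=1}^\infty\frac{a(n)\psi(n)}{n^s}
$$
is an entire function in $\cS$ with Gamma factor $q^{ds/2}\gamma(s)$, root number $\omega_\psi$ and the properties {\rm (i)} and {\rm (ii)}.
\end{thm}

By Theorem~\ref{thm:quasi} this applies to all $d>32$. The last theorem prescribes a pole or a zero.

\begin{thm}\label{thm:pole} Assume that $\zeta(s)\neq 0$ for $\sigma>1-\delta$, and let $s_0\ne s_1$ be points on the critical line.
\begin{enumerate}
\item[(a)] There is a Dirichlet series $U$ satisfying {\rm (S1), (S2), (S4)} and without zeros for $\sigma>1/2$, such that $(s-s_0)U(s)$ is entire of finite order and $U$ has a pole at $s_0$.
\item[(b)] There is $F\in\cR$ with $F(s_0)=0$ and $F(s_1)\ne0$.
\end{enumerate}
\end{thm}

An element $P\neq1$ of $\cS$ or $\cR$ is called prime in that semigroup if it cannot divide a product without dividing one of the factors. Combining Theorems~\ref{thm:quasi} and \ref{thm:pole} we get:

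\begin{cor}\label{thm:UF} The function $\zeta$ is primitive but not prime in $\cS$, so factorization into primitive functions is not unique. There is a function in $\cS$ with a simple pole at $s=1$ which is not divisible by $\zeta$. The semigroup $\cR$ has no prime elements.
\end{cor}

\begin{rem}\label{thm:remark2} {\rm The classical Riemann hypothesis allows $\delta=1/2$, hence all $d>4$ in Theorem~\ref{thm:main}. Independently of Theorem~\ref{thm:quasi}, our proofs thus show that the Riemann hypothesis for $\zeta$ is incompatible with unique factorization in $\cS$.}
\end{rem}

\section{Proofs} We begin with a construction which covers both Theorem~\ref{thm:main} and Theorem~\ref{thm:pole}. Since $d>2/\delta$, we can fix $h,h_1,\kappa$ with
$$
\frac1d<h<h_1<\frac{\delta}{2},\quad 1<\kappa<\min(2,dh).
$$
We put
$$
b=\frac12+h,\quad b_1=\frac12+h_1,\quad \sigma_0=\frac12-h_1,\quad \Omega=\{s\mid \sigma_0<\sigma<b_1\}.
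$$
Then $2\sigma_0>1-\delta\ge 1/2$, and $\Omega$ is symmetric about the critical line. We write $\ell(t)=\log(3+|t|)>1$, and $V_x$ is the line $\Rea w=x$ oriented upwards. Sums and products over $p$ are taken over the odd primes.

The first lemma is the only place where the zero-free half-plane is used. For a Dirichlet character $\psi$ modulo $q$, not necessarily primitive, let
$$
K_\psi(z)=\sum_p\frac{\psi(p)\log p}{p^z}-\frac{e(\psi)}{z-1},\quad \Rea z>1,
$$
where $e(\psi)=1$ if $\psi$ is principal and $e(\psi)=0$ otherwise. For $q=1$ we write $K$.

\begin{lemma}\label{thm:kernel} If $L(s,\psi)\ne0$ for $\sigma>1-\delta$, then $K_\psi$ extends holomorphically to $\Rea z>1-\delta$, and
$$
|K_\psi(x+iy)|\le C\left(\log q+\ell(y)\right)^\alpha,\quad 2\sigma_0\le x\le 2,
$$
where $C$ and $\alpha\in(0,1)$ depend only on $\delta$ and $\sigma_0$.
\end{lemma}

{\it Proof:} Fix $x_0\in(1-\delta,2\sigma_0)$, so $x_0>1/2$, and let $\psi_1$ be the primitive character inducing $\psi$. The sum over $p$ differs from $-(L'/L)(z,\psi_1)$ by a series over the higher prime powers and the primes dividing $2q$. For $x\ge x_0$ this series converges absolutely and is $\cO(\log 2q)$. For $z=x+iy$ with $x_0\le x\le2$ we have
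$$
\frac{L'}{L}(z,\psi_1)+\frac{e(\psi)}{z-1}=\sum_{|\mathrm{Im}\,\rho-y|\le1}\frac{1}{z-\rho}+\cO(\log q+\ell(y)),
$$
where the sum is over non-trivial zeros and has $\cO(\log q+\ell(y))$ terms, cf. \cite[Lemmas 12.1, 12.6 and Theorems 10.13, 10.17]{M:V}. By assumption $|z-\rho|\ge x_0-1+\delta$. This gives the continuation, and the estimate with exponent $1$ for $x_0\le x\le 2$.

On $V_2$ we have $K_\psi=\cO(1)$. For fixed real $y_0$, the function $K_\psi(z)\exp((z-iy_0)^2)$ is bounded in the strip $x_0\le x\le2$. It is $\cO(\log q+\ell(y_0))$ on the left edge and $\cO(1)$ on the right edge. Hadamard's three lines theorem at the point $x+iy_0$ proves the assertion with $\alpha=(2-2\sigma_0)/(2-x_0)$. $\quad\square$

\medskip
The Euler factors will be built from the polynomials
$$
\Pi_a(z)=1-az+(-1)^m\left(z^m-\overline{a}z^{m-1}\right),\quad |a|<1.
$$

\begin{lemma}\label{thm:local} We have $\Pi_a(z)=\prod_{j=1}^m(1-\beta_jz)$ with $|\beta_j|=1$ and $\beta_1\cdots\beta_m=1$. For $|z|<1$,
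$$
-\log\Pi_a(z)=az+r(a,z),\quad |r(a,z)|\le |az|^2+\frac{m|z|^4}{1-|z|},
$$
where $r$ is continuous in $(a,z)$ and holomorphic in $z$.
\end{lemma}

{\it Proof:} At a zero of $\Pi_a$ we have $|1-az|=|z|^{m-1}|z-\overline a|$. The identity
$$
|1-az|^2-|z-\overline a|^2=(1-|a|^2)(1-|z|^2)
$$
excludes both $|z|<1$ and $|z|>1$. The product of the $\beta_j$ is read off from the leading coefficient. Finally $-\log\Pi_a(z)=\sum_{k\ge1}(\sum_j\beta_j^k)z^k/k$. The inner sum has modulus at most $m$, and for $k\le3$ it equals $a^k$, because $\Pi_a(z)=1-az+\cO(z^4)$. $\quad\square$

\medskip
If $|a_p|\le p^{-\sigma_0}$ for all $p$, then the terms of
\begin{equation}\label{eq:R}
R(s)=\sum_p r(a_p,p^{-s}),\quad \sigma>\sigma_0,
\end{equation}
are uniformly $\cO(p^{-4\sigma_0})$. As $4\sigma_0>1$, the function $R$ is holomorphic, and $|R|\le A_0$ with $A_0$ depending only on $m$ and $\sigma_0$. We put $A=A_0+1$ and
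$$
\cK=\{M \mbox{ holomorphic in }\Omega\mid |M(s)|\le A\ell(t)^\alpha\mbox{ for } s\in\Omega\}.
$$
By Montel's theorem $\cK$ is a compact convex subset of the Fr\'echet space of holomorphic functions in $\Omega$.

We allow the root number to be any continuous function $\omega(M)$ from $\cK$ to the unit circle. For $M\in\cK$ we define $\chi$ by \eqref{eq:FE} with $\omega=\omega(M)$, and
$$
\Theta=\chi\, e^{M^*-M}.
$$
The function $\chi$ is holomorphic for $\sigma<1$, has no zeros for $0<\sigma<1$, and $\chi\chi^*=1$. Hence $\Theta$ is holomorphic and zero-free in $\Omega$, and $|\chi|=|\Theta|=1$ on the critical line.

We also fix a point $s_0$ on the critical line, and for $0\le\eps\le1$ we put
$$
W(s)=\frac{z-i\eps}{z}\exp\left(\frac{i\eps z}{z^2-1}\right),\quad z=s-s_0,\quad s\in\Omega.
$$
Since $z^*=-z$, we have $W^*=W$. If $\eps=0$, then $W=1$. If $\eps>0$, then $W$ has one simple pole, at $s_0$, and one zero, at $s_0+i\eps$. For $1/2<\sigma<b_1$ it has the holomorphic logarithm
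$$
Y(s)=\Log(1-i\eps/z)+\frac{i\eps z}{z^2-1}.
$$
The terms of order $1/z$ cancel, so $Y(s)=\cO(\eps(3+|t|)^{-2})$ for $b\le\sigma<b_1$.

From now on we assume that
$$
\eta:=Q^{-2h}+\eps
$$
is sufficiently small. The constants $C$, the implied constants and the required smallness of $\eta$ are independent of $Q,\eps,M$ and $\omega$.

\medskip
{\bf Step 1.} We estimate $\Theta$.

Stirling's formula gives $(\Gamma'/\Gamma)(z)=\log|z|+\cO(1)$ in any half-plane $\Rea z\ge c>0$. Therefore
\begin{equation}\label{eq:chi}
\frac{\chi'}{\chi}(s)=-2\log Q-d\,\ell(t)+\cO(1),\quad s\in\Omega.
\end{equation}
We integrate \eqref{eq:chi} horizontally from the critical line. Using $\alpha<1$ and $\kappa<dh$ we find for $b\le\sigma<b_1$
\begin{equation}\label{eq:Theta1}
|\Theta(s)|\le CQ^{-2h}\exp\left(-dh\,\ell(t)+2A\ell(t)^\alpha\right)=\cO\left(Q^{-2h}e^{-\kappa\ell(t)}\right).
\end{equation}
In particular $|\Theta|\le1/2$ there.

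For $|\sigma-1/2|\le h$, Cauchy's estimate shows that the derivatives of $M$ and $M^*$ are $\cO(\ell(t)^\alpha)$, so
\begin{equation}\label{eq:Theta2}
\frac{\Theta'}{\Theta}(s)=-2\log Q-d\,\ell(t)+\cO(\ell(t)^\alpha),\quad |\sigma-1/2|\le h.
\end{equation}
For large $Q$ the real part of \eqref{eq:Theta2} is negative for all $t$, and then $|\Theta|$ is strictly decreasing in $\sigma$ in this strip. Together with \eqref{eq:Theta1} this gives
\begin{equation}\label{eq:inner}
|\Theta(s)|<1,\quad 1/2<\sigma<b_1.
\end{equation}
Consequently
$$
G:=\Log(1+\Theta)+Y
$$
is holomorphic for $1/2<\sigma<b_1$, and
\begin{equation}\label{eq:G}
|G(s)|\le C\eta\,(3+|t|)^{-\kappa},\quad b\le\sigma<b_1.
\end{equation}

\medskip
{\bf Step 2.} We attach an Euler product to $M$.

In accordance with \eqref{eq:g} we define
\begin{equation}\label{eq:ap}
a_p=\frac{\log p}{2\pi i}\int_{V_b}p^{w-1}G(w)\,dw.
\end{equation}
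Since $\kappa>1$ and $b-1<-\sigma_0$, it follows from \eqref{eq:G} that for small $\eta$
\begin{equation}\label{eq:apbound}
|a_p|\le C\eta\,p^{b-1}\log p\le p^{-\sigma_0}.
\end{equation}
With $R$ as in \eqref{eq:R}, the function
\begin{equation}\label{eq:F}
F(s):=\prod_p\Pi_{a_p}(p^{-s})^{-1}=\exp\Big(\sum_pa_pp^{-s}+R(s)\Big)
\end{equation}
is therefore holomorphic and zero-free for $\sigma>b$, and bounded in every smaller half-plane. By Lemma~\ref{thm:local} it has the form \eqref{eq:Euler} with $a(p)=a_p$. The coefficients of $F$ are majorized by those of $\zeta^m$, and those of $\log F$ are bounded by $m$. Thus $F$ satisfies (S1), (S2) and (iii).

\medskip
{\bf Step 3.} We move the line of integration.

For $\sigma>b$ we may insert \eqref{eq:ap} and sum under the integral sign, which gives
\begin{equation}\label{eq:conv}
\sum_pa_pp^{-s}=\frac1{2\pi i}\int_{V_b}\frac{G(w)}{s-w}\,dw+J(s),
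\end{equation}
where
$$
J(s)=\frac1{2\pi i}\int_{V_b}G(w)K(s+1-w)\,dw.
$$
For $s\in\Omega$ and $w=b+iy$ we have $2\sigma_0<\Rea(s+1-w)<2$ and $\ell(t-y)\le2\ell(t)\ell(y)$. By Lemma~\ref{thm:kernel} and \eqref{eq:G}, the function $J$ is holomorphic in all of $\Omega$, and $|J(s)|\le C\eta\,\ell(t)^\alpha$.

For $s\in\Omega$ we next define
$$
I(s)=\frac1{2\pi i}\int_{V_x}\frac{G(w)}{s-w}\,dw,\quad \max(\sigma,b)<x<b_1.
$$
By \eqref{eq:G} and Cauchy's theorem the value does not depend on $x$, so $I$ is holomorphic in $\Omega$. Taking account of the pole at $w=s$ we get
\begin{equation}\label{eq:res}
\frac1{2\pi i}\int_{V_b}\frac{G(w)}{s-w}\,dw=G(s)+I(s),\quad b<\sigma<b_1.
\end{equation}
Let $b_2=(b+b_1)/2$. For $\sigma\le b_2$ we estimate $I$ from its definition with $x=(b_2+b_1)/2$, and for $\sigma>b_2$ we use \eqref{eq:res}. In both cases $|s-w|$ is bounded below, so $|I|\le C\eta$ in $\Omega$.

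We now define $TM=I+J+R$. We have shown that
\begin{equation}\label{eq:T}
|TM(s)-R(s)|\le C\eta\,\ell(t)^\alpha,\quad s\in\Omega,
\end{equation}
and \eqref{eq:F}, \eqref{eq:conv} and \eqref{eq:res} combine to
\begin{equation}\label{eq:key}
F=e^{G+TM}=W(1+\Theta)e^{TM},\quad b<\sigma<b_1.
\end{equation}

\medskip
{\bf Step 4.} We find a fixed point.

Since $|R|\le A-1$, it follows from \eqref{eq:T} that $T$ maps $\cK$ into itself when $\eta$ is small. Suppose that $M_n\to M$ in $\cK$. The corresponding functions $G_n$ converge pointwise to $G$ and have the common majorant \eqref{eq:G}. By dominated convergence each $a_p$ converges, and so do $I(s)$, $J(s)$ and $R(s)$ for each $s\in\Omega$. Hence $TM_n\to TM$ pointwise, and locally uniformly by Vitali's theorem.

Thus $T$ is a continuous self-map of a non-empty compact convex set in a locally convex space. By the Schauder--Tychonoff theorem \cite[V.10.5]{D:S} there is $M\in\cK$ with $TM=M$, and we keep this $M$ from now on.

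\medskip
{\bf Step 5.} We continue $F$ to the whole plane.

Formula \eqref{eq:key} now reads
\begin{equation}\label{eq:HB}
F=We^M(1+\Theta)=W\left(e^M+\chi e^{M^*}\right).
\end{equation}
The right-hand side is meromorphic in $\Omega$, so it continues $F$ to $\sigma>\sigma_0$. From $W^*=W$ and $\chi\chi^*=1$ we get $F=\chi F^*$ in $\Omega$. As $\chi F^*$ is meromorphic for $\sigma<b_1$, this continues $F$ to $\mathbb C$, and (S4) holds. The function $F$ is entire if $\eps=0$. Otherwise its only possible singularity is a simple pole at $s_0$.

We know that $F$ is bounded for $\sigma\ge b_2$. By \eqref{eq:inner} and \eqref{eq:HB} we have $|F|\le2|W|\exp(A\ell(t)^\alpha)$ for $1/2\le\sigma\le b_2$. For $\sigma\le1/2$ we use $F=\chi F^*$ and the bound $|\chi(s)|\le \exp(C_Q(1+|s|^2))$. It follows that $(s-s_0)F(s)$ has finite order.

Finally, $F$ has no zeros for $\sigma>1/2$. This follows from \eqref{eq:F} for $\sigma>b$, and from \eqref{eq:inner} and \eqref{eq:HB} for $1/2<\sigma\le b$.

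\bigskip
{\it Proof of Theorem~\ref{thm:main}.} We use the construction with $\eps=0$ and with $\omega(M)$ equal to the given constant. Then $F$ is entire, belongs to $\cR$ and satisfies (iii). For $\sigma<1/2$ the function $F^*$ has no zeros, so the zeros of $F=\chi F^*$ in that half-plane are the poles of $\gamma$.

On the critical line we write $\Theta(1/2+it)=e^{-i\varphi(t)}$ with $\varphi$ real and smooth. By \eqref{eq:Theta2},
$$
\varphi'(t)=-\frac{\Theta'}{\Theta}(1/2+it)=2\log Q+d\,\ell(t)+\cO(\ell(t)^\alpha)>0.
$$
According to \eqref{eq:HB} the zeros of $F$ on the line are the points where $\varphi(t)\in\pi+2\pi\mathbb Z$, and they are simple because $\Theta'\neq0$ there. This proves (i). We have $\varphi(t_{n+1})-\varphi(t_n)=2\pi$ and $\varphi'(t)\to\infty$, so $t_{n+1}-t_n\to0$, and \eqref{eq:gaps} follows from the mean-value theorem. $\quad\square$

\medskip
{\it Proof of Corollary~\ref{thm:RH}.} Only the last assertion remains. Write one of the functions $F$ as a product of primitive functions. The factors are holomorphic except at $s=1$, so they have no zeros $s\neq1$ with $\sigma>1/2$. Their orders at $s=1$ add up to $0$, so at least one factor does not vanish there, and this factor belongs to $\cR$. $\quad\square$

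\medskip
{\it Proof of Theorem~\ref{thm:twist}.} We carry out the construction for all primitive characters simultaneously, with $\eps=0$. Since $d>4/\delta$, we can now choose
$$
2/d<h<h_1<\delta/2,\quad 2<\kappa<dh.
$$
Let $q_\psi$ be the conductor of $\psi$, put $\ell_\psi(t)=\log q_\psi+\ell(t)$, and define $\cK_\psi$ like $\cK$ with $\ell_\psi$ in place of $\ell$. The product $\prod_\psi\cK_\psi$ is compact and convex in a countable product of Fr\'echet spaces.

For a family $(M_\psi)$ in this set we form $\Theta_\psi$ from $M_\psi$, $\omega_\psi$ and $q_\psi^{ds/2}\gamma(s)$. Replacing $Q$ by $Qq_\psi^{d/2}$ in \eqref{eq:chi} amounts to replacing $\ell$ by $\ell_\psi$. Hence \eqref{eq:Theta1}, \eqref{eq:Theta2} and \eqref{eq:inner} hold with $\ell_\psi$, uniformly in $\psi$, and $G_\psi=\Log(1+\Theta_\psi)$ satisfies
$$
|G_\psi(s)|\le C\eta\,q_\psi^{-\kappa}(3+|t|)^{-\kappa},\quad b\le\sigma<b_1.
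$$
There are at most $q$ primitive characters of conductor $q$, and $\kappa>2$, so
\begin{equation}\label{eq:sumchar}
\sum_\xi q_\xi^{-\kappa}\log(3q_\xi)<\infty,
\end{equation}
where $\xi$ runs through the primitive characters. The numbers
$$
a_p=\sum_\xi\overline{\xi(p)}\,\frac{\log p}{2\pi i}\int_{V_b}p^{w-1}G_\xi(w)\,dw
$$
therefore satisfy \eqref{eq:apbound}. We define $F$ by \eqref{eq:F}. Then for $\sigma>b$
$$
F_\psi(s)=\exp\Big(\sum_pa_p\psi(p)p^{-s}+R_\psi(s)\Big),\quad R_\psi(s)=\sum_pr(a_p,\psi(p)p^{-s}),
$$
and $|R_\psi|\le A_0$ for $\sigma>\sigma_0$.

The character $\psi\overline\xi$ modulo $q_\psi q_\xi$ is principal exactly when $\xi=\psi$. In place of \eqref{eq:conv} we thus obtain
$$
\sum_pa_p\psi(p)p^{-s}=\frac1{2\pi i}\int_{V_b}\frac{G_\psi(w)}{s-w}\,dw+J_\psi(s),
$$
where
$$
J_\psi(s)=\sum_\xi\frac1{2\pi i}\int_{V_b}G_\xi(w)K_{\psi\overline\xi}(s+1-w)\,dw.
$$
We have $\log(q_\psi q_\xi)+\ell(t-y)\le2\ell_\psi(t)\ell_\xi(y)$. Lemma~\ref{thm:kernel} and \eqref{eq:sumchar} now show that $J_\psi$ is holomorphic in $\Omega$ with $|J_\psi(s)|\le C\eta\,\ell_\psi(t)^\alpha$, where $C$ is independent of $\psi$.

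Define $I_\psi$ from $G_\psi$ as in Step 3. For large $Q$ the map $(M_\psi)\mapsto(I_\psi+J_\psi+R_\psi)$ takes $\prod_\psi\cK_\psi$ into itself, and each coordinate is continuous by dominated convergence, as in Step 4. At a fixed point we have $F_\psi=e^{M_\psi}(1+\Theta_\psi)$ for every $\psi$. Step 5 and the proof of Theorem~\ref{thm:main} then apply to each $F_\psi$. $\quad\square$

\medskip
{\it Proof of Theorem~\ref{thm:pole}.} Fix any $\lambda_j,\mu_j$ with $d>2/\delta$, and let $m=5$. Since $s_0$ lies on the critical line, the two functions
$$
\omega_\pm(M)=\pm\frac{\gamma(s_0)}{\overline{\gamma(s_0)}}\exp\left(M(s_0)-\overline{M(s_0)}\right)
$$
are continuous on $\cK$, have modulus $1$, and give $\Theta(s_0)=\pm1$.

For (a) we use $\omega_+$, a small $\eps>0$ and a large $Q$, and call the resulting function $U$. As $1+\Theta(s_0)=2$, formula \eqref{eq:HB} shows that $U$ has a pole at $s_0$. The other properties were established in Steps 2 and 5.

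For (b) we use $\omega_-$ and $\eps=0$. For each large $Q$ we get a fixed point $M$ and a function $F\in\cR$ with $F(s_0)=0$. When $Q\to\infty$, each $a_p$ tends to $0$ by \eqref{eq:apbound}. By \eqref{eq:R} and \eqref{eq:T}, $M=TM$ then converges pointwise to $\sum_pr(0,p^{-s})$. Writing $s_1-s_0=i\tau$ with $\tau\ne0$, we conclude that
$$
-\Theta(s_1)=\frac{\Theta(s_1)}{\Theta(s_0)}=Q^{-2i\tau}(u+o(1)),\quad Q\to\infty,
$$
where $u$ has modulus $1$ and is independent of $Q$. Let $Q\to\infty$ through values with $Q^{-2i\tau}u=-1$. Then $\Theta(s_1)\to1$, and \eqref{eq:HB} gives $F(s_1)\neq0$ for all large $Q$ in this sequence. $\quad\square$

\medskip
{\it Proof of Corollary~\ref{thm:UF}.} Let $P\in\cS$ have two distinct zeros $s_0,s_1$ on the critical line, and take $U$ and $F$ from Theorem~\ref{thm:pole}. Both $P$ and $F$ cancel the pole of $U$, so $UP$ and $UF$ belong to $\cS$, and
\begin{equation}\label{eq:two}
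P\cdot(UF)=(UP)\cdot F.
\end{equation}
Now $P$ does not divide $UP$, because $U\notin\cS$. It does not divide $F$, because $P(s_1)=0\neq F(s_1)$. Hence $P$ is not prime in $\cS$.

This applies to $P=\zeta$, which is primitive since its degree is $1$. If factorization were unique, every primitive function would be prime, so uniqueness fails. Moreover $U(1)\ne0$, so $U\zeta\in\cS$ has a simple pole at $s=1$, and we have just seen that it is not divisible by $\zeta$.

Finally, any $P\ne1$ in $\cR$ has positive degree. By the Riemann--von Mangoldt formula for $\cS$, cf. \cite{Se}, it has infinitely many non-trivial zeros, and they lie on the critical line. All four factors in \eqref{eq:two} then belong to $\cR$, so $P$ is not prime in $\cR$. $\quad\square$

\end{document}
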